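\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\scl{\mathrm{scl}}
\def\Cr{\mathrm{Cr}}
\def\Aut{\mathrm{Aut}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\NS{\mathrm{NS}}
\def\diam{\mathrm{diam}}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\F{\mathbb F}
\def\Hb{\mathbb H}
\def\Pb{\mathbb P}
\def\Ycl{\mathcal Y}
\def\Vcl{\mathcal V}

\title{Stable commutator length in the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

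\begin{abstract}
We prove that stable commutator length (scl) has a spectral gap for integral chains in the complex plane Cremona group, and we determine which birational maps have positive scl. The gap depends on the characteristic. Over every algebraically closed field of positive characteristic, there are polynomial automorphisms of the plane whose scl in the Cremona group is positive and arbitrarily small.

The main step is a uniform rigidity theorem: over $\C$, if the axis of a loxodromic map follows one of its translates for a fixed number of periods, then the two lines coincide. It follows that the exponent in the Cantat--Lamy construction of normal subgroups can be chosen independently of the map.
\end{abstract}

\maketitle

\section{Introduction}

Stable commutator length measures how many commutators are needed, per power, to write large powers of a group element. It extends to finite formal sums $g_1+\dots+g_n$, called \emph{integral chains}. One says that a group has a \emph{spectral gap} for elements, or for chains, if the positive values of scl on them are bounded away from zero.

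Gaps are a feature of negative curvature. Calegari--Fujiwara \cite{CF} found one in every hyperbolic group. Bestvina--Bromberg--Fujiwara \cite{BBF} found one in mapping class groups, where they also described the elements of positive scl. Chen--Heuer \cite{CH} proved a gap for chains in right-angled Artin and Coxeter groups. Gap theorems for automorphisms of K3 and Enriques surfaces appear in recent work of Kikuta--Takada--Takatsu \cite{KTT}.

The \emph{Cremona group} $\Cr(k)$ is the group of birational transformations of $\Pb^2_k$. It acts on an infinite dimensional hyperbolic space $\Hb$, and since the work of Cantat \cite{Can} it has been studied in close analogy with mapping class groups. It has many quasimorphisms \cite{CL,DGO,Lo1}. However, its action on $\Hb$ is not acylindrical, so the method of \cite{CF} does not apply, and the known lower bounds for scl depend on the element. To our knowledge it was not known whether $\Cr(k)$ has a gap for any algebraically closed $k$, or which of its elements have positive scl.

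We answer both questions over $\C$.

\begin{theoremA}[Spectral gap]\label{A}
There is a constant $C>0$ such that every integral chain $c$ in $\Cr(\C)$ satisfies $\scl(c)=0$ or $\scl(c)\ge C$.
\end{theoremA}

\begin{theoremA}[Elements of positive scl]\label{B}
An element $g\in\Cr(\C)$ has $\scl(g)>0$ if and only if either
\begin{enumerate}
\item $g$ is loxodromic and no positive power of $g$ is conjugate to its inverse, or
\item $g$ is a Halphen twist whose average translation $\tau(g)$ (Definition \ref{def:tau}) is nonzero.
\end{enumerate}
\end{theoremA}

We have not tried to compute $C$. Its existence is not a formal consequence of the action on $\Hb$, as the answer is the opposite in positive characteristic.

\begin{theoremA}[No gap in positive characteristic]\label{C}
Let $k$ be algebraically closed of characteristic $p>0$. For every $m\ge1$ there is $g\in\Aut(\A^2_k)$ such that
$$0<\scl_{\Cr(k)}(g)\le\scl_{\Aut(\A^2_k)}(g)\le\frac1{2m}.$$
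\end{theoremA}

\subsection{The spectral gap: overview of the proof}
Our strategy comes from Chen--Heuer \cite{CH}, who work with actions on trees. If scl is small, then two axes overlap for many periods. The discrepancy between the corresponding translations lies in a chain of subgroups. If all such chains have bounded depth, then an overlap of boundedly many periods already forces an exact algebraic relation. This bound on depth, their BCMS condition, takes the place of acylindricity.

In the Cremona group, the scheme leads to the following statement. We write $N(Y)$ for the closed $1$-neighborhood of a subset $Y\subset\Hb$.

\begin{theoremA}[Uniform rigidity]\label{D}
There is a constant $M$ with the following property. Let $f\in\Cr(\C)$ be loxodromic with axis $A$ and translation length $L$. If $g\in\Cr(\C)$ and $\diam\big(N(A)\cap N(gA)\big)>ML$, then $gA=A$.
\end{theoremA}

Rigidity of axes was introduced by Cantat--Lamy \cite{CL}. Shepherd-Barron \cite{SB} proved that axes are rigid with a bound depending on $f$. The new point is that the number of periods is universal.

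Two steps are needed that have no counterpart in \cite{CH}. First, overlaps in $\Hb$ are only approximate, so it is not clear that the discrepancies generate a group with a fixed point. We prove this by a Margulis lemma with polynomial constants (Theorem \ref{thm:margulis}). Second, chains of finite subgroups of $\Cr(\C)$ can be arbitrarily long. We show that the chains produced by conjugating with a loxodromic map nevertheless have bounded depth (Theorem \ref{thm:depth}).

Theorem \ref{D} also sharpens the small cancellation theorem of \cite{CL}.

\begin{corollaryA}\label{E}
There is $n_0$ with the following property. Let $f\in\Cr(\C)$ be loxodromic, and suppose that every element preserving its axis conjugates $f$ to $f^{\pm1}$. Then the normal closure of $f^n$ is a proper subgroup of $\Cr(\C)$ for all $n\ge n_0$.
\end{corollaryA}

\subsection{Elements with small scl}
Chen--Heuer also show that deep chains of subgroups produce small values of scl. Their examples rest on an identity that holds for the first $m$ powers of an element and then fails. In characteristic $p$, the translations of $\A^2$ form an infinite elementary abelian group, and it contains chains of any depth. We use them to build H\'enon maps $g$ and $f$ such that $f$ is conjugate to its inverse and $g^m f^{-m}$ is a translation, although the axis of $g$ cannot be reversed. This gives Theorem \ref{C}.

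\subsection{Organization}
Section \ref{sec:back} collects the results that we quote. In Section \ref{sec:qm} we construct quasimorphisms from families of lines or horoballs with short overlaps. The Margulis lemma is proved in Section \ref{sec:marg} and the bound on depth in Section \ref{sec:depth}. Section \ref{sec:gap} contains the proofs of Theorems \ref{A}, \ref{B} and \ref{D} and of Corollary \ref{E}. Theorem \ref{C} is proved in Section \ref{sec:charp}.

\section{Background}\label{sec:back}
Throughout, $k$ is algebraically closed. A constant is \emph{absolute} if it depends on nothing.

\subsection{Stable commutator length and quasimorphisms}
A \emph{quasimorphism} is a map $\phi\colon G\to\R$ whose \emph{defect} $D(\phi)=\sup|\phi(gh)-\phi(g)-\phi(h)|$ is finite. It is \emph{homogeneous} if $\phi(g^n)=n\phi(g)$ for all $n\in\Z$. The \emph{homogenization} $g\mapsto\lim\phi(g^n)/n$ is homogeneous, with defect at most $2D(\phi)$. We extend quasimorphisms linearly to chains, and we access scl only through the following theorem.

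\begin{theorem}[Bavard duality, {\cite[Theorem 2.79]{Cal}}]\label{thm:bavard}
If the chain $c$ vanishes in $H_1(G;\R)$, then $\scl_G(c)=\sup\phi(c)/2D(\phi)$. The supremum is over homogeneous quasimorphisms of nonzero defect.
\end{theorem}

The group $\Cr(k)$ is generated by involutions, so this applies to all of its chains. Homogeneous quasimorphisms are conjugation invariant, and on virtually abelian groups they are homomorphisms. If one vanishes on a normal subgroup, then it descends to the quotient.

\subsection{The Picard--Manin space}
References for this subsection are \cite{Can,BC}. Let $Z$ be the free abelian group with a basis consisting of the class $\ell$ of a line and one class $e_q$ for each point $q$ of $\Pb^2_k$, proper or infinitely near. This basis is orthogonal for the intersection form, with $\ell^2=1$ and $e_q^2=-1$. For $y=d\ell-\sum\mu_qe_q$ we call the $\mu_q$ the \emph{multiplicities} of $y$, and we set $\omega(y)=3d-\sum\mu_q$.

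In the Hilbert completion of $Z\otimes\R$, the set $\Hb=\{x\mid x^2=1,\ x\cdot\ell>0\}$ is a complete real hyperbolic space, with $\cosh d(x,y)=x\cdot y$. The group $\Cr(k)$ acts on it by isometries, and $\deg g=\ell\cdot g\ell$.

Let $W_\infty$ be generated by all permutations of the $e_q$ and the reflections in the classes $\ell-e_q-e_{q'}-e_{q''}$. It preserves $Z$, the intersection form and $\omega$. Elements of $W_\infty\ell$ are \emph{line classes}, and elements of $W_\infty(\ell-e_q)$ are \emph{conic classes}. We use two facts from \cite[\S5]{BC}: the group $\Cr(k)$ acts through $W_\infty$, and line classes have nonnegative multiplicities. So do conic classes, since they are limits of positive multiples of line classes.

A map $f$ is \emph{loxodromic} if $\lambda(f)=\lim(\deg f^n)^{1/n}>1$. It then translates a unique line, its \emph{axis}, by $L(f)=\log\lambda(f)$.

\begin{theorem}[Blanc--Cantat \cite{BC}]\label{thm:BC}
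There is an absolute constant $L_0>0$ such that $L(f)\ge L_0$ for every loxodromic $f$. Moreover, $f$ has a conjugate of degree at most $e^{18}\lambda(f)^{345}$.
\end{theorem}

\begin{theorem}[\cite{DF,Can,BD}]\label{thm:types}
An element of $\Cr(\C)$ that is not loxodromic is of one of the following types.
\begin{enumerate}
\item \emph{Elliptic}: it fixes a point of $\Hb$. It then has finite order or is conjugate into $\PGL_3(\C)$.
\item A \emph{Jonqui\`eres twist}: it is parabolic, and conjugate into the group $\PGL_2(\C(x))\rtimes\PGL_2(\C)$ that preserves a pencil of lines.
\item A \emph{Halphen twist}: it is parabolic, and conjugate to an automorphism of a Halphen surface $X$. Here $X$ is a blow-up of $\Pb^2$ at nine points, on which a multiple of $-K_X$ defines a relatively minimal genus one fibration.
\end{enumerate}
A loxodromic element preserves no fibration.
\end{theorem}

\subsection{Bounded subgroups}
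A subgroup of $\Cr(k)$ is \emph{bounded} if its elements have bounded degree. Equivalently, it fixes a point of $\Hb$. The Zariski closure of a bounded subgroup is bounded and is a linear algebraic group, and conjugation is a homeomorphism for the Zariski topology \cite[\S2]{BF}.

\begin{theorem}\label{thm:groups}
The following hold in $\Cr(\C)$.
\begin{enumerate}
\item (Serre \cite[Theorem 5.3]{Se}) There is an integer $J$ such that every finite subgroup has a normal abelian subgroup of rank at most $2$ whose index divides $J$.
\item (Enriques, see \cite{Bl}) A connected algebraic subgroup is conjugate into $\PGL_3(\C)$, into $\PGL_2(\C)^2$, or into the automorphism group of a Hirzebruch surface of index $n\ge2$. In the last group, the maps $(x,y)\mapsto(x,y+P(x))$ with $\deg P\le n$ form a normal subgroup $U$ of codimension $4$.
\item (Cantat, appendix to \cite{DP}) A subgroup that contains a loxodromic element and an infinite bounded normal subgroup is conjugate into the monomial group $(\C^*)^2\rtimes\GL_2(\Z)$.
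\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:fix}
A bounded subgroup of $\Cr(k)$ normalized by a loxodromic element $f$ fixes the axis of $f$ pointwise.
\end{lemma}
\begin{proof}
Its fixed set is nonempty, closed, convex and $f$-invariant, so it contains the axis.
\end{proof}

\section{Quasimorphisms from short overlaps}\label{sec:qm}
We build quasimorphisms by adding up large projections. The idea is standard, compare \cite{BBF,HO}, but we need to know how the defect depends on the size of the overlaps.

Let $Y\subset\Hb$ be a line or a horoball. A \emph{coordinate} for $Y$ is a function $\xi_Y\colon\Hb\to\R$ of the following kind. For a line, it is the nearest point projection followed by an isometry $Y\to\R$. For a horoball, it is a horizontal Euclidean coordinate in an upper half-space model where $Y$ is the region of height at least $1$.

Let $\gamma$ be a geodesic segment, and let $I_Y=\gamma\cap N(Y)$, which is an interval. Elementary hyperbolic geometry gives an absolute constant $C_0\geq1$ with these properties.
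\begin{enumerate}
\item[(a)] If $d(\gamma,Y)\ge r\ge1$, then $\xi_Y$ varies by at most $C_0e^{-r}$ along $\gamma$.
\item[(b)] If $I_Y\ne\emptyset$, then $d(z,Y)\ge d(z,I_Y)-C_0$ for all $z\in\gamma$.
\item[(c)] If $Y$ is a line, then $\xi_Y$ varies by at most $|I_Y|$ along $I_Y$. The same holds for a horoball when $I_Y\ne\gamma$ and $|I_Y|\le1$.
\end{enumerate}

\begin{proposition}\label{prop:qm}
Let $G$ act on $\Hb$ by isometries. Let $\Ycl$ be a $G$-invariant family, with coordinates such that $\xi_{gY}\circ g-\xi_Y$ is constant for all $g$ and $Y$. Assume that either
\begin{itemize}
\item $\Ycl$ consists of lines, and $\diam(N(Y)\cap N(Y'))\le B$ for $Y\ne Y'$, where $B\ge1$; or
\item $\Ycl$ consists of horoballs and the sets $N(Y)$ are pairwise disjoint. In this case put $B=1$.
\end{itemize}
Then there is a homogeneous quasimorphism $\phi$ on $G$ with $D(\phi)\le C_1B$, where $C_1$ is absolute, such that the following hold.
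\begin{enumerate}
\item If $g$ preserves $Y\in\Ycl$, then $\phi(g)=\xi_Y\circ g-\xi_Y$.
\item In the case of lines, $\phi(g)=0$ if $g$ is not loxodromic, or if its axis meets every $N(Y)$ in length less than $3B$.
\item In the case of horoballs, $\phi(g)=0$ if $g$ preserves a horoball disjoint from every $N(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\kappa=3B+2C_0$ and $\chi(s)=\mathrm{sign}(s)\max(|s|-\kappa,0)$. Define
$$\Phi(x,y)=\sum_{Y\in\Ycl}\chi\big(\xi_Y(y)-\xi_Y(x)\big).$$
Call $Y$ \emph{large} for $\gamma=[x,y]$ if its term is nonzero. By (a), $\xi_Y$ then varies by more than $3B$ along $I_Y$.

For lines, the large intervals $I_Y$ are thus longer than $3B$. Their pairwise overlaps are at most $B$, so no point lies in three of them. For horoballs, the large intervals are disjoint, and each is longer than $1$ or equal to $\gamma$. In both cases the sum is finite, and for every $m\in\gamma$ and $j\ge0$,
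\begin{equation}\label{eq:count}
\#\{Y\text{ large}\mid d(m,I_Y)\le j\}=O(1+j).
\end{equation}
All implied constants in this proof are absolute. The function $\Phi$ is antisymmetric and $G$-invariant.

We claim that $\Phi(x,y)+\Phi(y,z)+\Phi(z,x)=O(\kappa)$. Each $Y$ contributes $\chi(s_1)+\chi(s_2)+\chi(s_3)$, where $s_1+s_2+s_3=0$. This is at most $3\kappa$ in absolute value, because $|\chi(s)-s|\le\kappa$. It is also at most $2\min|s_i|$, because $\chi$ is odd and $1$-Lipschitz. It vanishes unless $Y$ is large for some side.

Consider those $Y$ that are large for $[x,y]$. Let $m$ be the point of $[x,y]$ nearest to $z$, and put $j=d(m,I_Y)$. Suppose that $j>0$, say with $I_Y\subset[x,m]$. Every geodesic from $I_Y$ to $[y,z]$ passes within $O(1)$ of $m$. By (b) and the convexity of $d(\cdot,Y)$, we get $d([y,z],Y)\ge j-O(1)$. So by (a), the contribution of $Y$ is $O(e^{-j})$ once $j$ exceeds an absolute constant. Summing with the help of \eqref{eq:count} proves the claim.

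Hence $g\mapsto\Phi(o,go)$ is a quasimorphism of defect $O(B)$. Moving $o$ changes it by a bounded function, so its homogenization $\phi$ does not depend on $o$.

For (1), take $o\in Y$. No other member of $\Ycl$ is large for $[o,g^no]$. For (3) and for the loxodromic case of (2), take $o$ in the horoball or on the axis. Then no member is large. Finally, for lines we have $|\Phi(x,y)|\le\sum_{Y\text{ large}}|I_Y|\le2d(x,y)$. So $\phi(g)=0$ whenever $d(o,g^no)/n\to0$.
\end{proof}

\section{A Margulis lemma}\label{sec:marg}
This section is valid in every characteristic. Let $\Hb^+$ be the closure of the set of points of $\Hb$ that are proportional to a finite sum of line classes.

\begin{theorem}\label{thm:margulis}
There is an absolute constant $\epsilon_0>0$ such that for every $x\in\Hb^+$, the elements $g\in W_\infty$ with
$$d(x,gx)\le\epsilon_0\,(x\cdot\ell)^{-6}$$
have a common fixed point in $\Hb$.
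\end{theorem}

We will find a family of integral classes on which $x$ takes few values in some range. A gap between these values cannot be crossed by a small displacement, so the classes below the gap form an invariant set. The normalization of $x$ and the estimate \eqref{eq:noether} go back to Noether's inequality; see \cite{BC,Lo2} for related uses.

\begin{proof}
By approximation, and after shrinking $\epsilon_0$, we may assume that $x$ is proportional to a sum of line classes. Then $x\cdot y$ attains a minimum over all line classes $y$. Conjugating in $W_\infty$, we may assume that the minimum is attained at $\ell$. This does not increase $x\cdot\ell$. Write
$$x=n\ell-\sum m_qe_q,\qquad m_q\ge0,\qquad n^2-\sum m_q^2=1,$$
where $m_1\ge m_2\ge m_3$ are the three largest multiplicities. Since $2\ell-e_1-e_2-e_3$ is a line class,
$$a:=n-m_1-m_2-m_3\ge0.$$
Put $F=\ell-e_1$ and $t=x\cdot F=a+m_2+m_3$. From $n^2-m_1^2\ge1$ we get $t\ge1/(2n)$.

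Let $\epsilon=\epsilon_0n^{-6}$, and let $S=S^{-1}$ be the set of elements that move $x$ by at most $\epsilon$. If $y^2\ge-1$, then $|\dot z\cdot y|\le|z\cdot y|+1$ along any unit speed geodesic $z$. Therefore
\begin{equation}\label{eq:small}
|x\cdot gy-x\cdot y|\le6n\epsilon\qquad\text{if } g\in S,\ y^2\ge-1\text{ and }|x\cdot y|\le2n.
\end{equation}
For $y=d\ell-\sum\mu_qe_q\in Z$, direct expansion gives
\begin{equation}\label{eq:noether}
x\cdot y=da+\omega(y)m_3+\sum_{q=1,2}(d-\mu_q)(m_q-m_3)+\sum_{q\ne1,2}\mu_q(m_3-m_q).
\end{equation}
If $y$ is a line class or a conic class with $d\ge2$, then $0\le\mu_q\le d-1$ for all $q$.

\smallskip
\emph{Step 1: line classes.} A line class $y\ne\ell$ has $d\ge2$ and $\omega(y)=3$, so \eqref{eq:noether} gives $x\cdot y\ge n+a$. If $m_1\le n/4$, then $a\ge n/4$, and $S$ fixes $\ell$ by \eqref{eq:small}. From now on assume $m_1>n/4$.

\smallskip
\emph{Step 2: conic classes.} Let $\eta=1/(6n)$. We claim that the number of conic classes $y$ with $x\cdot y\le t+\eta$ is bounded by an absolute constant $C_2$.

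If $d=1$, then $y=\ell-e_q$ with $m_q\ge m_1-\eta\ge n/12$. There are at most $144$ such $q$.

If $d\ge2$, then \eqref{eq:noether} with $\omega(y)=2$ gives
$$\eta\ge x\cdot y-t\ge a+(m_1-m_3)+\sum_{q\ne1,2}\mu_q(m_3-m_q).$$
So every $q$ with $\mu_q\ne0$ satisfies $a+m_1-m_q\le\eta$. As $n\le a+3m_1$, this implies $m_q\ge n/3-\eta$. At most eight points have such a multiplicity, because $(n-3\eta)^2>n^2-1$. Thus $y$ is supported on a fixed set of at most eight points. The Cauchy--Schwarz inequality now gives $(3d-2)^2\le8d^2$, so $d\le11$. This proves the claim.

Hence $(t,t+\eta)$ contains an open interval of length $\eta/(C_2+1)$ free of values $x\cdot y$ with $y$ a conic class. Let $\Omega$ be the finite set of conic classes with value below this interval. It contains $F$. By \eqref{eq:small}, it is $S$-invariant when $\epsilon_0$ is small.

Distinct conic classes intersect positively. So if $|\Omega|\ge2$, then the sum of $\Omega$ has positive square, and it gives the required fixed point. We may therefore assume that $S$ fixes $F$.

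\smallskip
\emph{Step 3: components of fibers.} Now $S$ preserves the set
$$\Vcl=\{v\in Z\mid v^2=-1,\ \omega(v)=1,\ v\cdot F=0\}=\{e_q,\ F-e_q\mid q\ne1\},$$
on which $0\le x\cdot v\le t$. At most $16n^2/t^2\le64n^4$ points satisfy $m_q\ge t/4$. So at most $128n^4$ elements of $\Vcl$ have value in $(t/4,t/2)$. This interval has length at least $1/(8n)$, and hence contains an open interval of length $1/(1032n^5)$ free of values.

Let $\Vcl^-$ consist of the elements with value below this gap. By \eqref{eq:small}, it is $S$-invariant when $\epsilon_0$ is small. So are the set $\Vcl^+=\{F-v\mid v\in\Vcl^-\}$, which is disjoint from $\Vcl^-$, and the remainder $\Vcl^0$.

Define $y=\ell-\sum_{q\ne1}\mu_qe_q$, where $\mu_q$ is $0$, $\frac12$ or $1$ according as $e_q$ lies in $\Vcl^-$, $\Vcl^0$ or $\Vcl^+$. The sum is finite. We have $y\cdot F=1$, and $y\cdot v$ equals $0$, $\frac12$ and $1$ on the three sets respectively.

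For $g\in S$, the class $gy-y$ is therefore orthogonal to $\Vcl$, so $gy=y+sF$ for some $s$. Comparing squares gives $s=0$. Thus $S$ fixes $y+s'F$ for all $s'$, and this class has positive square for large $s'$.
\end{proof}

\section{Chains of bounded subgroups}\label{sec:depth}
In this section $k=\C$. The next theorem plays the role that the BCMS condition plays in \cite{CH}.

\begin{theorem}[Bounded depth]\label{thm:depth}
There is an absolute constant $\Delta$ with the following property. Let $f,u\in\Cr(\C)$ with $f$ loxodromic, and put $u_i=f^iuf^{-i}$. If $\langle u_0,\dots,u_\Delta\rangle$ is bounded, then so is $\langle u_i\mid i\in\Z\rangle$.
\end{theorem}

We begin with two lemmas that hold in any group.

\begin{lemma}\label{lem:short}
Let $u_i=f^iuf^{-i}$. If $\langle u_0,\dots,u_j\rangle$ has order less than $2^j$, then it contains every $u_i$.
\end{lemma}
\begin{proof}
Not all of the $j$ inclusions $\langle u_0,\dots,u_i\rangle\le\langle u_0,\dots,u_{i+1}\rangle$ can be strict. When one is an equality, $f$ conjugates the finite group $\langle u_0,\dots,u_i\rangle$ into itself, and so normalizes it.
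\end{proof}

\begin{lemma}\label{lem:rank2}
Suppose that the subgroups $B_i=f^iB_0f^{-i}$, for $i=0,1,2$, lie in a finite abelian group $T$ of rank at most $2$. Then $f$ normalizes $B_0B_1$.
\end{lemma}
\begin{proof}
Passing to Sylow subgroups, assume that $T$ is a $p$-group. Write $B_i\cong\Z/p^a\times\Z/p^b$ with $a\ge b\ge0$. The $p^b$-torsion subgroup $T'$ of $T$ has order at most $p^{2b}$. So it lies in each $B_i$, and $B_i/T'$ is cyclic.

The conjugate groups $B_0\cap B_1$ and $B_1\cap B_2$ have the same order and lie between $T'$ and $B_1$. They are therefore equal, say to $T''$. The groups $B_i/T''$ are cyclic of a common order $p^s$, and $B_0B_1/T''\cong(\Z/p^s)^2$. This is the whole $p^s$-torsion subgroup of $T/T''$, so it contains $B_2/T''$. Hence $fB_0B_1f^{-1}=B_1B_2\le B_0B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Let $J$ be as in Theorem \ref{thm:groups}(1). Fix $j\ge4$ with $2^j>J^3$, and put $\Delta=j+11$. For $i\le\Delta$, let $H_i$ be the Zariski closure of $\langle u_0,\dots,u_i\rangle$, with identity component $H_i^\circ$. Both $H_i$ and $fH_if^{-1}$ lie in $H_{i+1}$.

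\smallskip
\emph{Case 1: $H_{j+2}$ is finite.} Let $T\le H_{j+2}$ be the abelian subgroup given by Theorem \ref{thm:groups}(1). Let $B_0$ be generated by the $J$-th powers in $H_j$. Then $B_i=f^iB_0f^{-i}$ lies in $T$ for $i=0,1,2$. Since $B_0$ contains the $J$-th powers in $H_j\cap T$, we have $[H_j:B_0]\le J^3$.

By Lemma \ref{lem:rank2}, $f$ normalizes $B_0B_1$. The element $u_1$ lies in both $H_j$ and $fH_jf^{-1}$, so it normalizes both $B_0$ and $B_1$. Hence $B_0B_1$ is a finite normal subgroup of $\langle f,u\rangle$. In the quotient, the image of $H_j$ has order at most $J^3<2^j$. By Lemma \ref{lem:short}, the group $\langle u_i\mid i\in\Z\rangle$ is finite.

\smallskip
\emph{Case 2: $\dim H_{j+2}\ge1$.} We first show that $\dim H_i\le8$ for $i<\Delta$. Otherwise, by Theorem \ref{thm:groups}(2), we may assume that $H_{i+1}^\circ$ acts on a Hirzebruch surface. The subgroups $H_i^\circ\cap U$ and $H_i^\circ\cap f^{-1}Uf$ have codimension at most $4$ in $H_i^\circ$, so they intersect nontrivially. Thus $f$ conjugates a nontrivial element of $U$ into $U$. Every nontrivial element of $U$ has field of invariants $\C(x)$. So $f$ preserves a fibration, which is impossible.

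The nine dimensions $\dim H_{j+2}\le\dots\le\dim H_{j+10}$ thus lie in $\{1,\dots,8\}$. So for some $i$ we have $H_i^\circ=H_{i+1}^\circ=fH_i^\circ f^{-1}$, and this infinite bounded group is normalized by $f$ and $u$. By Theorem \ref{thm:groups}(3), we may assume that $f$ and $u$ are monomial.

A group of monomial maps is bounded exactly when its image in $\GL_2(\Z)$ is finite, and such an image has order at most $12<2^j$. Lemma \ref{lem:short}, applied in $\GL_2(\Z)$, completes the proof.
\end{proof}

\section{Gaps in the complex Cremona group}\label{sec:gap}

\subsection{Rigidity of axes}
Let $f\in\Cr(k)$ be loxodromic with axis $A$ and translation length $L$. Let $o$ be the point of $A$ nearest to $\ell$. The classes $f^i\ell+f^{-i}\ell$ converge projectively to $o$ as $i\to\infty$, so $o\in\Hb^+$.

\begin{lemma}\label{lem:overlap}
Let $j\ge0$, and suppose that $\diam(N(A)\cap N(gA))>R\ge2(j+2)L+2$. Then there is $u\in\Cr(k)$ such that
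\begin{enumerate}
\item $d(o,f^iuf^{-i}o)\le C_3\,e^{(j+2)L-R/2}$ for $|i|\le j$, where $C_3$ is absolute, and
\item if $u$ fixes $A$ pointwise, then $gA=A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Some segment $\sigma\subset A$ of length $R-2$ lies within distance $2$ of $gA$. Multiplying $g$ on the left by a power of $f$, we may assume that the midpoint of $\sigma$ is within $L$ of $o$. Let $h=gf^{\pm1}g^{-1}$, with the sign chosen so that $h$ and $f$ translate in the same direction along the overlap. Put $u=f^{-1}h$.

A point of $\sigma$ at distance at least $s$ from its ends lies within $O(e^{-s})$ of $gA$. If $z$ and $fz$ are two such points, then $d(z,uz)=d(fz,hz)=O(e^{-s})$, because $f$ and $h$ have the same translation length. Taking $z=f^{-i}o$ gives (1).

If $u$ fixes $A$ pointwise, then $h=fu$ translates along $A$. So its axis $gA$ equals $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
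The statement is invariant under conjugation. By Theorem \ref{thm:BC}, we may thus assume that $\deg f\le e^{18+345L}$. With $r=d(\ell,o)$ we have
$$\deg f=\ell\cdot f\ell\ge\cosh^2r\cosh L-\sinh^2r\ge(\cosh L_0-1)\cosh^2r.$$
Since $L\ge L_0$, it follows that $o\cdot\ell=\cosh r\le e^{C_4L}$ for an absolute constant $C_4$. Using $L\ge L_0$ again, choose an absolute $M$ such that $ML\ge2(\Delta+2)L+2$ and
$$C_3\,e^{(\Delta+2)L-ML/2}\le\epsilon_0\,e^{-6C_4L}.$$

Apply Lemma \ref{lem:overlap} with $j=\Delta$ and $R=ML$, and put $u_i=f^iuf^{-i}$. By Theorem \ref{thm:margulis}, the group $\langle u_0,\dots,u_\Delta\rangle$ is bounded. By Theorem \ref{thm:depth}, so is $\langle u_i\mid i\in\Z\rangle$. This group is normalized by $f$, so $u$ fixes $A$ pointwise by Lemma \ref{lem:fix}. Hence $gA=A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
The small cancellation theorem of \cite[\S2]{CL} provides absolute constants $\rho$ and $C_5$ with the following property. Suppose that every element preserving $A$ conjugates $f$ to $f^{\pm1}$, and that the $\rho$-neighborhoods of distinct translates of $A$ meet in diameter at most $B$. Then the normal closure of $f^n$ is proper whenever $nL\ge C_5(B+1)$.

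Passing from $1$-neighborhoods to $\rho$-neighborhoods increases the overlap of two lines by a bounded amount. So Theorem \ref{D} gives $B=ML+O(1)$, and the corollary follows from $L\ge L_0$.
\end{proof}

In positive characteristic we will need rigidity without the uniform bound. This statement, and the use of Noetherianity to prove it, are due to Shepherd-Barron \cite{SB}. We include the short deduction from Theorem \ref{thm:margulis}.

\begin{proposition}\label{prop:anychar}
In any characteristic, $\diam(N(A)\cap N(gA))$ is bounded over all $g\in\Cr(k)$ with $gA\ne A$. If no element of $\Cr(k)$ reverses $A$, then $\scl_{\Cr(k)}(f)>0$.
\end{proposition}
\begin{proof}
Let $H$ be the closure of the group generated by all elements of $\Cr(k)$ that move $o$ by at most $\epsilon_0(o\cdot\ell)^{-6}$. It is bounded by Theorem \ref{thm:margulis}. Its closed subgroups $\bigcap_{|i|\le j}f^{-i}Hf^i$ therefore stabilize at some $j$. The limit is normalized by $f$, so it fixes $A$ pointwise. For this $j$ and for $R$ large, the element $u$ of Lemma \ref{lem:overlap} lies in the limit. This proves the first statement.

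If no element reverses $A$, then the translates of $A$ can be oriented equivariantly. Proposition \ref{prop:qm} then gives a homogeneous quasimorphism with $\phi(f)=L$.
\end{proof}

\subsection{Elliptic and parabolic elements}
For the rest of this section $k=\C$. We call a chain \emph{null} if every homogeneous quasimorphism of $\Cr(\C)$ vanishes on it. By Theorem \ref{thm:bavard}, adding a null chain does not change scl.

\begin{lemma}\label{lem:null}
Elliptic elements and Jonqui\`eres twists are null.
\end{lemma}
\begin{proof}
Over a field of characteristic zero, each of the maps $z\mapsto z+b$ and $z\mapsto az$ is a product of two involutions of $\Pb^1$. By the Bruhat decomposition, every element of $\PGL_2(\C(x))\rtimes\PGL_2(\C)$ is a product of boundedly many involutions. A homogeneous quasimorphism is thus bounded on this group, and so vanishes on it. Every element of $\PGL_3(\C)$ preserves a pencil of lines, so the lemma follows from Theorem \ref{thm:types}.
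\end{proof}

A Halphen twist fixes a unique point of $\partial\Hb$. This point is represented by the primitive isotropic class $F=-K_X\in Z$, which we call a \emph{Halphen class}. The stabilizer $\Gamma$ of $F$ preserves the genus one fibration. By uniqueness of the relatively minimal model, $\Gamma=\Aut(X)$.

Let $\Lambda=(F^\perp\cap\NS(X))/\Z F$, which is the negative definite $E_8$ lattice. The group $\Gamma$ acts on $\Lambda$ through a subgroup $P$ of the finite group $O(E_8)$. Fix $e\in\NS(X)$ with $e\cdot F=1$, and put $b(g)=ge-e\in\Lambda$.

\begin{definition}[Average translation]\label{def:tau}
For $g\in\Gamma$, set $\tau(g)=\frac1{|P|}\sum_{\pi\in P}\pi\, b(g)\in\Lambda\otimes\R$.
\end{definition}

Since $b(gh)=b(g)+g\,b(h)$, the map $\tau$ is a homomorphism. It does not depend on $e$. We extend it linearly to chains.

\begin{lemma}\label{lem:halphen}
Let $c$ be an integral chain in $\Gamma$.
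\begin{enumerate}
\item If $\tau(c)=0$, then $c$ is null.
\item If $\tau(c)\neq0$, then there is a homogeneous quasimorphism $\phi$ on $\Cr(\C)$ with $D(\phi)\le C_1$ and $|\phi(c)|\ge1/(4|O(E_8)|)$. It vanishes on all Halphen twists whose class is outside the orbit of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The group $\Gamma$ acts on the Euclidean space $\{y\in\NS(X)\otimes\R\mid y\cdot F=1\}/\R F$, with linear parts in $P$ and translation parts $b(g)$. An element in the kernel of this action sends each such $y$ to some $y+sF$, and $s=0$ by comparing squares. So it acts trivially on $\NS(X)$ and is elliptic.

By Lemma \ref{lem:null}, a homogeneous quasimorphism of $\Cr(\C)$ descends to the image of $\Gamma$. That image is virtually abelian, so we obtain a homomorphism. On the finite index subgroup of translations, it is a $P$-invariant linear function of $b(g)$, and hence a linear function of $\tau(g)$. By homogeneity, the same formula holds on all of $\Gamma$.

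(2) To each Halphen class $F'$ attach the horoball $Y_{F'}=\{x\mid x\cdot F'\le1/4\}$. For distinct Halphen classes and every $x\in\Hb$,
$$1\le F'\cdot F''\le2(x\cdot F')(x\cdot F'').$$
Since $2\exp(2)<16$, the sets $N(Y_{F'})$ are pairwise disjoint.

Let $w\in F^\perp\cap(\NS(X)\otimes\R)$ be a lift of the unit vector in the direction of $\tau(c)$. Then $\xi(x)=(x\cdot w)/(4\,x\cdot F)$ is a coordinate for $Y_F$. The vector $\tau(c)$ is $P$-invariant, so for $g\in\Gamma$ we have $g^{-1}w=w+sF$ for some $s$. Pairing with $e$ gives $s=b(g)\cdot w=\tau(g)\cdot w$. Therefore
$$\xi\circ g-\xi=\tfrac14\,\tau(g)\cdot w.$$

We may thus translate $\xi$ to the orbit of $Y_F$ and apply Proposition \ref{prop:qm}. This gives $\phi(c)=\frac14\tau(c)\cdot w$, as well as the stated vanishing. The lower bound holds because $|P|\,\tau(c)$ is a nonzero vector of $\Lambda$.
\end{proof}

\subsection{Proofs of Theorems \ref{A} and \ref{B}}

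\begin{proof}[Proof of Theorem \ref{A}]
Let $A$ be an axis. The elements that fix $A$ pointwise are elliptic. By Lemma \ref{lem:null}, every homogeneous quasimorphism of $\Cr(\C)$ therefore descends from the stabilizer of $A$ to its image in the isometry group of $A$. This image is discrete by Theorem \ref{thm:BC}. If it is dihedral, then every element preserving $A$ is null. Otherwise it is generated by the image of one loxodromic element $f_A$. Every element preserving $A$ is then an integer multiple of $f_A$ modulo null chains.

Together with conjugation invariance and Lemmas \ref{lem:null} and \ref{lem:halphen}(1), this lets us assume that
$$c=\sum_{i=1}^r n_if_i+\sum_{j=1}^s c_j.$$
Here the $n_i$ are nonzero integers, and the $f_i$ are loxodromic. Their axes $A_i$ lie in distinct orbits and cannot be reversed. Each $c_j$ is an integral chain of Halphen twists with a common class $F_j$, the $F_j$ lie in distinct orbits, and $\tau(c_j)\ne0$.

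If $r=s=0$, then $\scl(c)=0$. If $r=0<s$, then Lemma \ref{lem:halphen}(2) gives $\scl(c)\ge1/(8C_1|O(E_8)|)$.

Suppose that $r>0$, and that $L=L(f_1)$ is the largest of the translation lengths. By Theorem \ref{D}, Proposition \ref{prop:qm} applies to the orbit $\Ycl$ of $A_1$, with $B=ML$. The resulting quasimorphism satisfies $\phi(f_1)=L$ and $\phi(c_j)=0$.

We claim that $\phi(f_i)=0$ for $i>1$. Otherwise $A_i\cap N(Y)$ contains a segment $\sigma$ of length $3ML$ for some $Y\in\Ycl$. The segment $\sigma\cap f_i\sigma$ has length at least $3ML-L>ML$, and it lies in $N(Y)\cap N(f_iY)$. By Theorem \ref{D}, $f_iY=Y$. So $A_i=Y$, a contradiction. We conclude that
$$\scl(c)\ge\frac{|n_1|L}{2C_1ML}\ge\frac1{2C_1M}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The proof above shows that $\scl(g)>0$ exactly when $g$ is a Halphen twist with $\tau(g)\ne0$, or a loxodromic element whose axis $A$ cannot be reversed. An element that conjugates $g^m$ to $g^{-m}$, with $m>0$, reverses $A$.

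Conversely, suppose that $r$ reverses $A$. Then $rgr^{-1}\in g^{-1}K$, where $K$ is the bounded group that fixes $A$ pointwise. If $K$ is finite, then $rg^mr^{-1}=g^{-m}$ for some $m>0$.

If $K$ is infinite, then by Theorem \ref{thm:groups}(3) we may assume that the stabilizer of $A$ is monomial. The image of $K$ in $\GL_2(\Z)$ is finite, so $rg^mr^{-1}=g^{-m}t$ for some $m>0$ and $t\in(\C^*)^2$. The matrix of $g^m$ does not have the eigenvalue $1$. Hence $g^{-m}t$ is conjugate to $g^{-m}$ by an element of $(\C^*)^2$.
\end{proof}

\section{Scl in positive characteristic}\label{sec:charp}
Let $k$ have characteristic $p>0$, and fix $m\ge1$. H\'enon maps built from additive polynomials normalize the group of translations, a phenomenon that appears in \cite{CL,SB}. We use maps that conjugate certain translations to translations for a long but finite time.

\subsection{The maps}
Choose $t\in k$ such that $1,t,\dots,t^{6m}$ are linearly independent over $\F_p$. Let $V$ be the $\F_p$-span of $1,t,\dots,t^{3m}$. The polynomial $\Pi(X)=\prod_{v\in V}(X-v)$ satisfies $\Pi(X+v)=\Pi(X)$ for all $v\in V$.

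Fix distinct integers $a,b\ge2$ that are prime to $p$. Define $3$-periodic sequences by
$$(a_0,a_1,a_2)=(b,a,a),\qquad(\delta_0,\delta_1,\delta_2)=(0,1,0),\qquad P_j(X)=\Pi(X)^{a_j}+tX+\delta_j.$$
Let $x_{-1},x_0$ be the coordinates of $\A^2$, and define polynomials $x_j$ for all $j\in\Z$ by
\begin{equation}\label{eq:rec}
x_{j+1}+x_{j-1}=P_j(x_j).
\end{equation}
Let $g\in\Aut(\A^2_k)$ be given by $g^*x_j=x_{j+3}$. It is a product of three H\'enon maps, so it is loxodromic. Each of these is a product of two involutions, so $g$ vanishes in real homology. Define $y_j$ and $f$ in the same way, starting from $y_{-1}=x_{-1}$ and $y_0=x_0$, but omitting the constants $\delta_j$.

\begin{lemma}\label{lem:upper}
We have $\scl_{\Aut(\A^2_k)}(g)\le1/(2m)$.
\end{lemma}
\begin{proof}
Define $\beta_{-1}=\beta_0=0$ and $\beta_{j+1}=t\beta_j-\beta_{j-1}+\delta_j$. Then $\beta_j$ is a polynomial in $t$ over $\F_p$ of degree at most $j$. So $\beta_j\in V$ for $j\le3m$. By induction, $x_j=y_j+\beta_j$ for $-1\le j\le3m$. Thus $g^mf^{-m}$ is a translation, and in particular has finite order.

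Since $a_{-j}=a_j$, the rule $y_j\mapsto y_{-j}$ defines an automorphism, and it conjugates $f$ to $f^{-1}$. So every homogeneous quasimorphism $\phi$ vanishes on both $f$ and $g^mf^{-m}$. This gives $m|\phi(g)|\le D(\phi)$, and we conclude by Theorem \ref{thm:bavard}.
\end{proof}

\subsection{The axis cannot be reversed}

\begin{lemma}\label{lem:reverse}
Suppose that $r\in\Cr(k)$ reverses the axis of $g$. Then there are $s\in\Z$, $\alpha_j\in k^*$ and $\beta_j\in k$ such that $r^*x_j=\alpha_jx_{s-j}+\beta_j$ for all $j$.
\end{lemma}
\begin{proof}
The distance between $rg^i\ell$ and $g^{-i}\ell$ is bounded independently of $i\in\Z$. So the maps $r_i=g^irg^i$ have degree at most some $d$.

We first show that $r\in\Aut(\A^2_k)$. Let $E\subset\A^2$ be an irreducible curve. Choose a branch of $E$ at infinity, and let $o_j$ be the order of the pole of $x_j$ along it. The larger of $o_{-1}$ and $o_0$ is positive. By \eqref{eq:rec}, $o_j$ tends to infinity as $j\to\infty$ if $o_0\ge o_{-1}$, and as $j\to-\infty$ otherwise. Since $\deg g^i(E)\ge o_{3i}$, some curve $g^{-i}(E)$ has degree greater than $d$.

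The components of $r_i$ have no pole along that curve. So the components of $r=g^{-i}r_ig^{-i}$ have no pole along $E$. As $E$ was arbitrary, $r$ is polynomial. The same argument applies to $r^{-1}$.

By the Jung--van der Kulk theorem \cite{vdK}, $\Aut(\A^2_k)$ is the amalgam of its affine and triangular subgroups. The degree of a reduced word is the product of the degrees of its factors. So the $r_i$ move a base vertex of the Bass--Serre tree a bounded distance. It follows that $r$ preserves the axis of $g$ in the tree, and reverses it.

The vertices of triangular type correspond to coordinate functions $x$ of $\A^2$, up to the changes $x\mapsto\alpha x+\beta$. Those on the axis of $g$ are the $x_j$, in their natural order. This gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Scl does not increase under homomorphisms. By Lemma \ref{lem:upper} and Proposition \ref{prop:anychar}, it therefore suffices to show that no $r$ as in Lemma \ref{lem:reverse} exists.

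Apply $r^*$ to \eqref{eq:rec}, and eliminate $x_{s-j+1}$ using \eqref{eq:rec} at the index $s-j$. Since $x_{s-j-1}$ and $x_{s-j}$ are algebraically independent, we get $\alpha_{j+1}=\alpha_{j-1}$ and
\begin{equation}\label{eq:sym}
P_j(\alpha_jX+\beta_j)=\alpha_{j+1}P_{s-j}(X)+\beta_{j+1}+\beta_{j-1}.
\end{equation}
Comparing degrees gives $a_j=a_{s-j}$, so $3$ divides $s$.

By \eqref{eq:sym}, the polynomial
$$\Pi(\alpha_jX+\beta_j)^{a_j}-\alpha_{j+1}\Pi(X)^{a_j}=\prod_{\zeta^{a_j}=\alpha_{j+1}}\big(\Pi(\alpha_jX+\beta_j)-\zeta\,\Pi(X)\big)$$
has degree at most $1$. There are $a_j\ge2$ distinct roots $\zeta$, and at most one factor has degree less than $\deg\Pi$. So one of the factors is zero.

Hence $X\mapsto\alpha_jX+\beta_j$ permutes $V$. That is, $\beta_j\in V$ and $\alpha_jV=V$. Both $\alpha_j$ and $\alpha_jt^{3m}$ then lie in $V$, and the choice of $t$ forces $\alpha_j\in\F_p$. The constant terms of \eqref{eq:sym} now read
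$$\beta_{j+1}+\beta_{j-1}=t\beta_j+\delta_j-\alpha_{j+1}\delta_{-j}\qquad\text{for all }j\in\Z.$$

Regard the $\beta_j$ as polynomials in $t$ of degree at most $3m$. If they are not all zero, choose a nonzero $\beta_j$ of maximal degree. Then $t\beta_j$ has larger degree than every other term in the equation, which is impossible. So all $\beta_j$ vanish. For $j=1$ the equation becomes $0=\delta_1-\alpha_2\delta_{-1}=1$, a contradiction.
\end{proof}

In view of Proposition \ref{prop:qm}, these maps also show that Theorem \ref{D} fails in every positive characteristic.

\begin{thebibliography}{DGO}
\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Stable commutator length on mapping class groups}, Ann. Inst. Fourier 66 (2016).
\bibitem[Bl]{Bl} J. Blanc, \emph{Sous-groupes alg\'ebriques du groupe de Cremona}, Transform. Groups 14 (2009).
\bibitem[BC]{BC} J. Blanc and S. Cantat, \emph{Dynamical degrees of birational transformations of projective surfaces}, J. Amer. Math. Soc. 29 (2016).
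\bibitem[BD]{BD} J. Blanc and J. D\'eserti, \emph{Degree growth of birational maps of the plane}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015).
\bibitem[BF]{BF} J. Blanc and J.-P. Furter, \emph{Topologies and structures of the Cremona groups}, Ann. of Math. 178 (2013).
\bibitem[Cal]{Cal} D. Calegari, \emph{scl}, MSJ Memoirs 20, 2009.
\bibitem[CF]{CF} D. Calegari and K. Fujiwara, \emph{Stable commutator length in word-hyperbolic groups}, Groups Geom. Dyn. 4 (2010).
\bibitem[Can]{Can} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. 174 (2011).
\bibitem[CL]{CL} S. Cantat and S. Lamy, \emph{Normal subgroups in the Cremona group}, Acta Math. 210 (2013).
\bibitem[CH]{CH} L. Chen and N. Heuer, \emph{Stable commutator length in right-angled Artin and Coxeter groups}, arXiv:2012.04088.
\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
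\bibitem[DP]{DP} T. Delzant and P. Py, \emph{K\"ahler groups, real hyperbolic spaces and the Cremona group}, with an appendix by S. Cantat, Compos. Math. 148 (2012).
\bibitem[DF]{DF} J. Diller and C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. 123 (2001).
\bibitem[HO]{HO} M. Hull and D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013).
\bibitem[KTT]{KTT} K. Kikuta, Y. Takada and T. Takatsu, \emph{Gap theorems and achirality for automorphisms of K3 surfaces and Enriques surfaces}, arXiv:2604.04682.
\bibitem[Lo1]{Lo1} A. Lonjou, \emph{Non simplicit\'e du groupe de Cremona sur tout corps}, Ann. Inst. Fourier 66 (2016).
\bibitem[Lo2]{Lo2} A. Lonjou, \emph{Pavage de Vorono\"i associ\'e au groupe de Cremona}, Publ. Mat. 63 (2019).
\bibitem[Se]{Se} J.-P. Serre, \emph{A Minkowski-style bound for the orders of the finite subgroups of the Cremona group of rank 2 over an arbitrary field}, Mosc. Math. J. 9 (2009).
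\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Some effectivity questions for plane Cremona transformations}, arXiv:1311.6608.
\bibitem[vdK]{vdK} W. van der Kulk, \emph{On polynomial rings in two variables}, Nieuw Arch. Wiskunde (3) 1 (1953).
\end{thebibliography}

\end{document}
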